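\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\title{The Optimal Complexity of Subgradient-Based Methods\\ in Every Dimension and Accuracy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Real{\mathbb{R}}
\def\Cx{\mathbb{C}}
\def\Int{\mathbb{Z}}
\def\Ex{\mathbb{E}}
\def\eps{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\fv}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{method}{Method}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}
\maketitle

\begin{abstract}
We determine the complexity of non-smooth convex minimization for the class of all randomized methods built from subgradients, coordinatewise operations, and finite-precision sums over the coordinates, such as inner products.
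This class contains the mirror-descent and the dual-averaging methods with separable prox-functions and adaptive parameters, as well as bundle, quasi-Newton, and cutting-plane methods. No linear span or memory restriction is imposed.
For $1$-Lipschitz convex functions on $\Real^n$ with a minimizer in the unit ball, the number of subgradients and sums needed for an $\eps$-solution is
\[ \min\{\eps^{-2},\ \sqrt n/\eps,\ n^2\} \]
up to logarithmic factors, for every $n$ and $\eps$.
The classical methods are therefore optimal only for $\eps\gtrsim n^{-1/2}$.
The middle term is attained by a randomized method with the same storage and cost per iteration as the subgradient method.
The last term shows that, at high accuracy, a method with the oracle complexity of cutting-plane methods needs nearly $n$ sums per subgradient.
The lower bound comes from a communication problem on the spectrum of a product of unitary matrices.

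\medskip\noindent
\textbf{Keywords:} non-smooth convex optimization; subgradient-based method; mirror-descent method; dual-averaging method; lower complexity bounds; communication complexity
\end{abstract}

\section{Introduction}

\subsection{Background on the subgradient-based and the cutting-plane methods}

Consider the minimization of a $1$-Lipschitz convex function on $\Real^n$ which has a minimizer in the unit ball.
The Mirror-Descent Method (MDM) \cite{NY83} and the Dual-Averaging Method (DAM) \cite{Nes09} find an $\eps$-solution in $O(\eps^{-2})$ iterations.
Ito and Fukuda \cite{IF16} showed that both methods, and the double averaging method \cite{NS15}, belong to one family with a common analysis.
An iteration of this family evaluates one subgradient and solves one simple subproblem.

Such methods are called optimal because no method needs essentially fewer subgradients when $n\ge\eps^{-2}$ \cite{NY83}.
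For $n\ll\eps^{-2}$ this justification fails, since cutting-plane methods need only $O(n\log(1/\eps))$ subgradients.
Their iterations, however, are much more expensive.
It is therefore natural to ask for the best rate that can be reached with cheap iterations, and whether some better choice of weights, momentum, or scaling can approach the cutting-plane rate.

One formalization of this question, due to Woodworth and Srebro \cite{WS19}, limits the memory.
Superlinear lower bounds are known there \cite{MSSV22,CP23}.
The strongest one we know for randomized methods is $\tilde\Omega(n^2/\sqrt M)$ subgradients with $M$ bits of memory, at an accuracy polynomially small in $n$ \cite{MNS26}.
These bounds are not known to be tight, and they do not apply to methods which store many vectors.

A second line of work limits the flow of information.
Chen, Luo, and Zhang \cite{CLZ17} bound the number of communication rounds when the coordinates are split among machines, under assumptions on the form of the updates.
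Bit lower bounds for distributed linear algebra appear in \cite{DKS19,GLP24}.
Quadratic lower bounds are known for certain oracles which return one bit at a time \cite{BKM25}, but those oracles do not even permit a subgradient step at unit cost.

\subsection{Our contributions}

We count the two operations through which the coordinates of a first-order method interact: oracle calls, and sums over the coordinates.
All coordinatewise operations, all scalar computations, and all storage are free.
We call such methods \emph{vector methods} (Section~\ref{ssec-setting}).
Theorem~\ref{main} shows that their optimal cost is
\begin{equation}\label{N}
N(n,\eps):=\min\{\eps^{-2},\ \sqrt n/\eps,\ n^2\}
\end{equation}
up to logarithmic factors. Table~\ref{table} describes the three regimes.

\begin{table}[htbp]
\centering
\caption{Complexity of vector methods up to logarithmic factors. A star marks a result proved in this paper.}\label{table}
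\medskip
\begin{tabular}{c|c|l|l}
\hline
accuracy & complexity & attained by & lower bound\\ \hline\hline
$n^{-1/2}\le\eps$ & $\eps^{-2}$ & MDM, DAM \cite{NY83,Nes09,IF16} & \cite{NY83}\\ \hline
$n^{-3/2}\le\eps\le n^{-1/2}$ & $\sqrt n/\eps$ & *Method~\ref{alg} & *Theorem~\ref{lower}\\ \hline
$\eps\le n^{-3/2}$ & $n^2$ & center of gravity \cite{NY83} & *Theorem~\ref{lower}\\ \hline
\end{tabular}
\end{table}

The main part is the lower bound.
It holds although the oracle, which sees all coordinates at once, delivers a whole subgradient at unit cost.
We construct objective functions for which this subgradient carries only a logarithmic number of bits from any group of coordinates to the others.
A vector method then yields a communication protocol for solving linear systems, and we prove a lower bound for all such protocols.

The upper bound in the middle regime is attained by a subgradient method with a random initial momentum.
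Its weights are chosen so that the momentum is reflected instead of being accumulated, and an entropy inequality keeps the momentum small.

Several ideas are borrowed.
The reflection rule is a clipped form of the bouncy particle sampler \cite{PW12,BVD18}.
Averaging along Hamiltonian trajectories is used for smooth problems in \cite{WSF26}.
The terms of the form $\norm{Ax}_\infty$ in our hard instances follow \cite{MSSV22}.
Mixing in groups is related to communication in \cite{GV19} and studied for compact Lie groups in \cite{EKLM24}.
We also use the ray argument of Brudnyi and Ganzburg \cite{BG73}, and the parity argument of the polynomial method \cite{BBC01}.

The paper is organized in the following way.
Section~\ref{sec-existing} reviews the existing methods which cover the two outer regimes, and Section~\ref{sec-upper} treats the middle one.
Section~\ref{sec-comm} proves the communication bound, which Section~\ref{sec-lower} transfers to vector methods.

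\subsection{Problem setting and assumptions}\label{ssec-setting}

We write $\norm{\cdot}$ for the Euclidean or operator norm, $\log$ for the natural logarithm, and $t_+:=\max\{t,0\}$.
Let $\mathcal F_n$ be the class of convex $1$-Lipschitz functions $f:\Real^n\to\Real$ which have a minimizer $x^*$ with $\norm{x^*}\le1$.
A point $x$ with $f(x)-f(x^*)\le\eps$ is an \emph{$\eps$-solution}.
The case of a Lipschitz constant $M$ and a radius $R$ follows by replacing $\eps$ with $\eps/(MR)$.

A \emph{vector method with word length $b$} has any number of real registers for each coordinate, and a \emph{controller} with unlimited memory, computing power, and randomness.
The controller may order the following operations.
\begin{itemize}
\item \emph{Local operation.} Each coordinate applies a function to its own registers. The controller chooses these functions freely, and they may depend on the coordinate.
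\item \emph{Reduction.} Each coordinate $i$ supplies an integer $\xi_i$ with $|\xi_i|\le2^b$, and the controller receives $\sum_i\xi_i$.
\item \emph{Oracle call.} The coordinates supply a point $x$ with $\norm x_\infty\le2^b$. Coordinate $i$ receives the $i$-th entry of a subgradient $g(x)\in\partial f(x)$, and the controller receives $f(x)$ with an error of at most $2^{-b}$.
\end{itemize}
All maps are assumed to be Borel, and the output is a vector held in the registers.
The \emph{cost} is the worst-case total number of reductions and oracle calls.
The method \emph{solves} $\mathcal F_n$ to accuracy $\eps$ if it returns an $\eps$-solution with probability at least $2/3$, for every $f\in\mathcal F_n$ and every oracle as above.

\begin{example}\label{ex}
Linear combinations, diagonal scalings, clipping, and soft-thresholding are local operations.
One reduction gives an inner product of polynomially bounded vectors with an error of at most $2^{-b/2}$, once $b$ is a large multiple of $\log(n/\eps)$.
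Hence the following are vector methods when their scalars are computed in finite precision.
\begin{itemize}
\item[(i)] The methods of \cite{IF16} with a separable prox-function on a box, a simplex, or a Euclidean ball, with any adaptive parameters. The subproblem involves at most one Lagrange multiplier, which bisection finds with $O(b)$ reductions.
\item[(ii)] Bundle, conjugate gradient, and quasi-Newton methods. Here we count the inner products between the stored vectors.
\item[(iii)] Any method at all, if every subgradient is first sent to the controller by $n$ reductions.
\end{itemize}
\end{example}

\begin{theorem}\label{main}
There is an absolute constant $C$ such that the following hold for all $n\ge C$, $0<\eps\le1/4$, and $b\ge C\log(n/\eps)$.
\begin{itemize}
\item[(a)] Some vector method solves $\mathcal F_n$ to accuracy $\eps$ with cost $O\big(N(n,\eps)\log^{4}(n/\eps)\big)$.
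\item[(b)] Every vector method which solves $\mathcal F_n$ to accuracy $\eps$ has cost at least $\lfloor N(n,\eps)/(b\log^Cn)\rfloor$.
\end{itemize}
\end{theorem}

From now on, $n$ and $b/\log(n/\eps)$ are assumed to exceed suitable absolute constants.

\section{Existing optimal methods}\label{sec-existing}

\subsection{The subgradient method}
With the prox-function $\frac12\norm x^2$ and constant parameters, the MDM and the DAM on $\Real^n$ both become $x_0=0$, $x_{k+1}=x_k-\eps g(x_k)$.
The average of the first $\lceil\eps^{-2}\rceil$ iterates is an $\eps$-solution \cite{NY83}.
No reduction is used, so the cost is $O(\eps^{-2})$.

\subsection{The center of gravity method}
The controller starts from the unit ball $Q$, queries the centroid $x_k$ of the current set, and reads a vector $\tilde g_k$ with $\norm{\tilde g_k-g(x_k)}\le\eps/8$ by $n$ reductions.
If $\tilde g_k=0$, then $x_k$ is an $\eps$-solution.
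Otherwise the controller discards the points $y$ with $\fv{\tilde g_k}{y-x_k}>0$, which multiplies the volume by at most $1-1/e$ (Gr\"unbaum's inequality).
After $O(n\log(1/\eps))$ steps, some point $y\in x^*+\frac\eps4(Q-x^*)$ has been discarded.
At that step, $f(x_k)\le f(y)+\eps/4\le f(x^*)+3\eps/4$.
Returning the point with the least observed value therefore gives an $\eps$-solution at cost $O(n^2\log(1/\eps))$.

\section{A subgradient-based method for intermediate accuracy}\label{sec-upper}

In this section, $F$ is a convex $\frac12$-Lipschitz function with a minimizer $x_F$ and a subgradient mapping $g_F$.

\subsection{The reflection step}

Fix $\ell\ge8$ and $\alpha>0$ with $p:=\alpha\ell\le1/2$, and put $\chi(w):=\alpha\min\{w_+,\ell\}$.
Given a position $x$ and a velocity $v$, let $g:=g_F(x)$ and $c:=\sqrt{1-\norm g^2}\ge\sqrt3/2$.
Draw $\omega\sim\mathcal N(0,1)$ and set
\begin{equation}\label{reflect}
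w:=\fv gv+c\omega,\qquad
\lambda:=\begin{cases}2w&\text{with probability }\chi(w),\\0&\text{otherwise,}\end{cases}
\qquad v':=v-\lambda g.
\end{equation}
The weight $\lambda$ is always nonnegative.
For a random pair $(x,v)$ with finite second moments and finite differential entropy $H(x,v)$, define $\mathcal E(x,v):=\frac12\Ex\norm v^2-H(x,v)$.

\begin{lemma}\label{lem-reflect}
The step (\ref{reflect}) satisfies:
\begin{itemize}
\item[(i)] $\mathcal E(x,v')\le\mathcal E(x,v)-\alpha\Ex\fv gv+p^2+2e^{-\ell^2/32}$;
\item[(ii)] $\Ex[\lambda\mid x,v]\ge\alpha\big(\frac16+\fv gv\big)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $I$ be the indicator of the first case in (\ref{reflect}), and put $\omega':=\omega-\lambda c$, $Z:=(x,v,\omega)$, and $Z':=(x,v',\omega')$.
When $I=1$, the pair $(v,\omega)$ is reflected along the unit vector $(g,c)$, which changes $w$ into $-w$.
Hence
\begin{equation}\label{iso}
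\norm{v'}^2+\omega'^2=\norm v^2+\omega^2,
\end{equation}
and $(Z,I)\mapsto(Z',I)$ is a measure-preserving bijection.
It follows that $H(Z')=H(Z)+H(I|Z)-H(I|Z')$.

We bound $H(I|Z')$ by the cross-entropy of the rule which assigns the probability $\chi(-w(Z'))$ to $I=1$.
The contributions of the event $I=1$ then cancel, and
\begin{align*}
H(Z')-H(Z)&\ge\Ex\Big[(1-\chi(w))\log\frac{1-\chi(-w)}{1-\chi(w)}\Big]
\ge\Ex[\chi(w)-\chi(-w)]-p^2\\
&\ge\alpha\Ex\fv gv-\alpha\Ex(w-\ell)_+-p^2.
\end{align*}

Next, we discard $\omega'$.
Let $\rho(t):=\kappa^{-1}(2\pi)^{-1/2}\exp(-t^2/2+(|t|-\ell/4)_+)$ be a probability density. A Gaussian tail estimate gives $\log\kappa\le e^{-\ell^2/32}$.
We have $H(x,v')\ge H(Z')+\Ex\log\rho(\omega')$ and $H(Z)=H(x,v)+\frac12\log(2\pi e)$.
Together with (\ref{iso}), these give
\[ \mathcal E(x,v')-\mathcal E(x,v)\le-\big(H(Z')-H(Z)\big)-\Ex(|\omega'|-\ell/4)_++\log\kappa. \]
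If $w>\ell$, then $I=1$ has conditional probability $p\ge\alpha$, and in that case $|\omega'|\ge w-|\omega|$. Therefore
\[ \Ex(|\omega'|-\ell/4)_+\ge\alpha\Ex(w-\ell)_+-\Ex(|\omega|-\ell/2)_+\ge\alpha\Ex(w-\ell)_+-e^{-\ell^2/32}. \]
Combining the last three displays proves (i).

(ii) We have $w\chi(w)\ge\alpha(w_+-\frac14)$.
The convex function $t\mapsto\Ex(t+c\omega)_+$ lies above its tangent $c/\sqrt{2\pi}+t/2$ at zero.
Since $2c/\sqrt{2\pi}-\frac12\ge\frac16$, the assertion follows.
\end{proof}

\subsection{Convergence analysis of one run}

Suppose that $F(\bar x)-F(x_F)\le\Delta$ and $\norm{\bar x-x_F}\le R$.
With a large absolute constant $C_0$, set
\[ \ell:=C_0\log\frac{nR}\Delta,\quad \beta:=\frac{400n\ell}\Delta,\quad \tau:=\frac{50R}{\sqrt{\beta\Delta}},\quad J:=\lceil(\beta\tau\ell)^2\rceil,\quad h:=\frac\tau J,\quad\alpha:=\beta h. \]
Then $Jp^2\le1$ and $Jp=1000\,\ell^{3/2}\sqrt n\,R/\Delta$.
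A \emph{run} starts from independent $x_0\sim\mathcal N(\bar x,\sigma^2I)$ and $v_0\sim\mathcal N(0,I)$, where $\sigma:=\Delta/(100\sqrt n)$.
For $k=1,\dots,J$, it computes
\begin{equation}\label{run}
x_k:=x_{k-1}+hv_{k-1},\qquad v_k:=v_{k-1}-\lambda_kg_F(x_k),
\end{equation}
where $\lambda_k$ is obtained by applying (\ref{reflect}) to $(x_k,v_{k-1})$.
Its output $\hat x$ equals $x_k$, for an independent index $k\in\{1,\dots,J-1\}$ drawn with probability proportional to $J-k$.

\begin{theorem}\label{thm-run}
If $R\ge400\Delta\sqrt{n\ell}$, then $\Ex F(\hat x)-F(x_F)\le0.94\Delta$ and $\Ex\max_k\norm{x_k-\bar x}\le72R$.
\end{theorem}

\begin{proof}
Write $\delta_k:=F(x_k)-F(x_F)$, $e_k:=\Ex\delta_k$, and $D_k:=\norm{x_k-x_F}^2$.
Then $e_0\le1.005\Delta$, $\Ex\delta_0^2\le2\Delta^2$, and $\Ex D_0\le2R^2$.
By convexity,
\begin{equation}\label{conv}
h\fv{g_F(x_k)}{v_{k-1}}\ge\delta_k-\delta_{k-1}.
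\end{equation}

We first bound the velocity.
The map $(x,v)\mapsto(x+hv,v)$ preserves volume, and hence preserves $\mathcal E$.
Lemma~\ref{lem-reflect} (i) and (\ref{conv}) give, for $C_0$ large,
\[ \mathcal E(x_k,v_k)+\beta e_k\le\mathcal E(x_0,v_0)+\beta e_0+2 . \]
From (\ref{iso}) we have the crude bounds $\Ex\norm{v_k}^2\le n+J$ and $\Ex D_k\le(2R+\tau\sqrt{n+J})^2$.
As Gaussian laws maximize entropy for a given second moment,
\[ H(x_k,v_k)-H(x_0,v_0)\le\frac n2\log\frac{\Ex D_k}{n\sigma^2}+\frac n2\log\frac{\Ex\norm{v_k}^2}n\le n\ell, \]
again for $C_0$ large. Consequently,
\begin{equation}\label{energy}
\tfrac12\Ex\norm{v_k}^2+\beta e_k\le\beta e_0+2n\ell\le\beta\Delta',\qquad\Delta':=1.01\Delta.
\end{equation}
The second assertion follows, because $\sigma\sqrt n+\tau\sqrt{2\beta\Delta'}\le72R$.

For the first assertion, (\ref{run}) gives the identity
\[ D_{k+1}-2D_k+D_{k-1}=-2h\lambda_k\fv{g_F(x_k)}{x_k-x_F}+h^2(\norm{v_k}^2+\norm{v_{k-1}}^2). \]
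Here $\lambda_k\fv{g_F(x_k)}{x_k-x_F}\ge\lambda_k\delta_k$, since $\lambda_k\ge0$.
By Lemma~\ref{lem-reflect} (ii) and (\ref{conv}),
\[ \Ex\lambda_k\delta_k\ge\frac\alpha6e_k+\beta\,\Ex(\delta_k-\delta_{k-1})\delta_k\ge\frac\alpha6e_k+\frac\beta2\Ex(\delta_k^2-\delta_{k-1}^2). \]
Using (\ref{energy}) for the two velocities, we obtain
\[ \frac73e_k+2e_{k-1}\le4\Delta'-\frac1h\Ex(\delta_k^2-\delta_{k-1}^2)-\frac1{\beta h^2}\Ex(D_{k+1}-2D_k+D_{k-1}). \]
Multiply this by $J-k$ and sum over $1\le k<J$.
The weights add up to at least $J^2/4$, and
\begin{gather*}
\textstyle\sum(J-k)e_{k-1}\ge\sum(J-k)e_k-J\Delta',\qquad \sum(J-k)(\delta_k^2-\delta_{k-1}^2)\ge-J\delta_0^2,\\
\textstyle\sum(J-k)(D_{k+1}-2D_k+D_{k-1})=D_J-D_0-J(D_1-D_0).
\end{gather*}
Since $\Ex(D_1-D_0)=h^2n$, we arrive at
\[ \frac{13}3\big(\Ex F(\hat x)-F(x_F)\big)\le4\Delta'+\frac{8\Delta'}J+\frac{8\Delta^2}\tau+\frac{8R^2}{\beta\tau^2}+\frac{4n}{\beta J}\le4.06\Delta, \]
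where we used $\tau\ge1000\Delta$ and $J\ge10^6$.
\end{proof}

\subsection{The complete method}

Let $f\in\mathcal F_n$ and $\Lambda:=10^5$.
Define the convex $\Lambda$-Lipschitz function $r$ by $r(x):=\frac\eps2\norm x^2$ for $\norm x\le\Lambda/\eps$, and $r(x):=\Lambda\norm x-\Lambda^2/(2\eps)$ otherwise.
We take $F:=(f+r)/(2+2\Lambda)$.

\begin{method}[Reflected subgradient method]\label{alg}
Set $\bar x:=0$ and $\Gamma:=1$. While $\Gamma>\eps/2$, do the following.
\begin{enumerate}
\item Perform $\lceil C_0\log(1/\eps)\rceil$ independent runs (\ref{run}) from $\bar x$, with $\Delta:=\Gamma/(2+2\Lambda)$ and $R:=5\Gamma/\eps$.
\item Replace $\bar x$ by the output with the least value of $f(x)+\frac\eps2\norm x^2$, and replace $\Gamma$ by $0.98\Gamma$.
\end{enumerate}
Return $\bar x$.
\end{method}

The ratio $R/\Delta$ is the same at all stages, and hence so is $\ell=O(\log(n/\eps))$.

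\begin{corollary}\label{cor-upper}
If $\eps\sqrt{n\ell}\le1$, Method~\ref{alg} can be implemented as a vector method which solves $\mathcal F_n$ to accuracy $\eps$ at cost $O(\sqrt n\,\eps^{-1}\log^{7/2}(n/\eps))$.
It stores $O(1)$ vectors and performs $O(n)$ arithmetic operations per oracle call.
\end{corollary}

\begin{proof}
We show that, with high probability, $\bar x$ always minimizes $f+r$ up to $\Gamma$.
This is true at the start.
Since $\min(f+r)\le f(x^*)+\eps/2$, it implies at the end that $\bar x$ is an $\eps$-solution.

Suppose that it is true at some stage.
Then $r(\bar x)\le2\Gamma$, so $\norm{\bar x}\le2\sqrt{\Gamma/\eps}$.
Likewise $\norm{x_F}\le1$.
Thus $\norm{\bar x-x_F}\le R$, and Theorem~\ref{thm-run} applies.
By Markov's inequality, a run reduces the gap to $0.97\Gamma$ with probability at least $3/100$.

We implement a run as follows.
\begin{itemize}
\item Each step is declared active with probability $p$. An inactive step has $\lambda_k=0$, and an active step reflects with probability $\chi(w)/p$. This is equivalent to (\ref{reflect}). Consecutive inactive steps are merged into one vector update. We stop after $200Jp$ active steps, which happens with probability at most $1/200$.
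\item We use $\eps x$ in place of $\nabla r(x)$. This is exact unless the run leaves the ball of radius $\Lambda/\eps$. By Theorem~\ref{thm-run}, that has probability at most $365/\Lambda<1/200$. While the run stays in the ball, all vectors are bounded by a polynomial in $n/\eps$. Otherwise we truncate entries that are out of range.
\item An active step needs one oracle call and two reductions, for $\fv gv$ and $\norm g^2$. Their rounding changes the conditional law of $w$ by $O(2^{-b/2})$ in total variation. Hence the rounded run can be coupled with the exact one so that they differ with probability at most $1/200$.
\end{itemize}
An implemented run therefore succeeds with probability at least $1/100$.
The function used for the selection is at least $f+r$, with equality in the ball, and we evaluate it with an error of at most $\eps/400$.
So each of the $O(\log(1/\eps))$ stages achieves the gap $0.98\Gamma$, except with probability $\eps^{C_0/100}$.
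Finally, a run costs $O(Jp)=O(\ell^{3/2}\sqrt n/\eps)$.
\end{proof}

If $\eps\sqrt{n\ell}>1$, then $\eps^{-2}\le\sqrt{n\ell}/\eps$ and the subgradient method suffices.
Together with Section~\ref{sec-existing}, this proves Theorem~\ref{main} (a).

\section{Construction of a hard communication problem}\label{sec-comm}

Fix an odd integer $m\ge\log^{30}n$ and an integer $B\ge1$ with $\nu:=mB\le n$. We use the parameters
\begin{gather*}
s:=\lceil10^4\log n\rceil,\qquad a:=\frac s{200m},\qquad K:=\lceil\log^7n\rceil,\\
\eta:=\log^{-3}n,\qquad q:=\Big\lfloor\frac{\eta\nu}{40s\log n}\Big\rfloor,\qquad S:=\frac{\nu m}{\log^{13}n}.
\end{gather*}
Note that $q$ is of order $\nu/\log^5n$.
Let $G:=U(m)^B$ be the group of block-diagonal unitary matrices on $\Cx^\nu$. We write $|A|$ for the Haar probability of $A\subset G$.
For a unitary matrix $V$, let $\theta(V)\in[0,\pi]$ be the smallest absolute value of the argument of an eigenvalue.

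In the \emph{spectral problem}, player $l\in\{1,\dots,K\}$ holds a matrix $U_l\in G$.
Let $W_1,\dots,W_B$ be the blocks of $W:=U_K\cdots U_1$.
It is promised that every block is either \emph{close}, meaning $\theta(W_j)\le a$, or \emph{far}, meaning $\theta(W_j)\ge10a$.
The players share random numbers and broadcast bits, and they must find the parity of the number of close blocks.

We will place a gap in the spectrum of each block at a variable angle.
The acceptance probability of a short protocol turns out to be a trigonometric polynomial of low degree in these angles, and such a polynomial cannot compute a parity.

\subsection{The distribution of the blocks}

For $\phi\in\Real$, let $\mu_\phi$ be the law on $U(m)$ with density $Z^{-1}|\det(I-e^{-i\phi}V)|^{2s}$ with respect to Haar measure.
The constant $Z$ does not depend on $\phi$.
Since $\det(I-V)$ has Haar mean $1$, we have $Z\ge1$.

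\begin{lemma}\label{lem-spectrum}
There is $\varphi\in\frac{2\pi}m\Int$ with $0<\varphi\le4000\pi s/m$ such that $\mu_0(\theta<10a)\le n^{-10}$ and $\mu_\varphi(\theta>a)\le n^{-10}$.
\end{lemma}

\begin{proof}
By Weyl's integration formula, the eigenvalues under $\mu_0$ have a density proportional to $|\det[(1-z_i)^sz_i^{j-1}]|^2$.
They thus form a determinantal process.
Its kernel is the projection in $L^2(dt/2\pi)$ onto the polynomials in $z=e^{it}$ of degree less than $m':=m+s$ that are divisible by $(1-z)^s$.
Its intensity $\rho(t)$ is the maximum of $|P(e^{it})|^2$ over such polynomials $P$ of norm one.
In particular, $\rho\le m'$ and $\int(m'-\rho)\,dt/2\pi=s$.

The function $P(e^{it})$ vanishes to order $s$ at $t=0$, and its $s$-th derivative is at most $m'^{s+1/2}$ in modulus.
For $|t|\le10a$, Taylor's formula gives $\rho(t)\le m'(em'|t|/s)^{2s}\le2me^{-2s}$. This proves the first bound.

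The $2000$ arcs of half-length $a$ centered at $-2\pi js/m$, $1\le j\le2000$, are disjoint.
On one of them, with center $-\varphi$ say, the integral of $(m'-\rho)/2\pi$ is at most $s/2000$.
The expected number of eigenvalues in this arc is then at least $s/(200\pi)-s/2000\ge s/1000$.
For a determinantal projection process, the number of points in an arc is distributed as a sum of independent Bernoulli variables \cite{HKPV06}.
So the arc is empty with probability at most $e^{-s/1000}\le n^{-10}$.
Rotating by $\varphi$ gives the second bound.
\end{proof}

\subsection{Decay of the high frequencies}

Consider the unitary representation of $U(m)$ on $(\bigwedge\Cx^m)^{\otimes s}\otimes(\overline{\bigwedge\Cx^m})^{\otimes s}$, where $\bigwedge\Cx^m$ is the full exterior algebra.
Its weights are integer vectors with entries in $[-s,s]$.
Take the tensor product of $B$ copies, one for each block.
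For $k\in\Int^B$, let $\Pi_k$ be the subrepresentation of $G$ on which $(e^{it_1}I,\dots,e^{it_B}I)$ acts as $e^{i\fv kt}$.
Expanding each determinant in traces of exterior powers gives
\begin{equation}\label{expand}
\prod_{j=1}^B|\det(I-e^{-i\phi_j}W_j)|^{2s}=\sum_k(-1)^{k_1+\dots+k_B}e^{-i\fv k\phi}\tr\Pi_k(W),\qquad\sum_k\dim\Pi_k=4^{s\nu}.
\end{equation}
For a block-diagonal Hermitian matrix $X$, write $\Pi_k(e^{iX})=e^{i\Pi_k'(X)}$.
The bound on the weights gives
\begin{equation}\label{type}
\norm{\Pi_k'(X)}\le s\tr|X|\le s\sqrt\nu\,\norm X_F,
\end{equation}
where $\norm\cdot_F$ is the Frobenius norm.
We call $k$ \emph{high} if $\sum_j\dist(k_j,m\Int)>\eta\nu$.

We use the following consequence of the logarithmic Sobolev inequality on $U(m)$, whose constant is $O(1/m)$ \cite[Appendix]{MM13}.
There is an absolute $c_1>0$ such that, if $A\subset G$ and $|A|\ge1/2$, then
\begin{equation}\label{conc}
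\big|\{Ue^{iX}:U\in A,\ \norm X_F\le r\}\big|\ge1-2e^{-c_1mr^2}\qquad(r>0),
\end{equation}
where $X$ ranges over block-diagonal Hermitian matrices.

\begin{lemma}\label{lem-decay}
If $k$ is high and $A\subset G$ satisfies $|A|\ge e^{q-S}$, then $\norm{\int_A\Pi_k(U)\,dU}\le2e^{-q/2}|A|$.
\end{lemma}

\begin{proof}
Fix unit vectors $\xi,\xi'$ and put $\psi(U):=\fv{\xi'}{\Pi_k(U)\xi}$, so that $|\psi|\le1$.
It suffices to prove that $|\psi|\le e^{-q/2}$ outside a set of measure $e^{-S}$.

\emph{Step 1: $\psi$ is small on average.}
Take a weight of an irreducible component of $\Pi_k$, and consider its entries in block $j$. They sum to $k_j$.
Let $t$ be their median, and let $r_j\le m/2$ be the larger of the numbers of entries above $t$ and below $t$.
Then $|k_j-tm|\le2sr_j$.
Permuting these entries produces at least $\binom m{r_j}\ge2^{r_j}$ distinct weights of the same component.
Hence every component has dimension at least $2^{\eta\nu/(2s)}\ge n^{13q}$.
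Schur orthogonality gives $\int|\psi|^2\le n^{-13q}$, so $|\psi|\le n^{-6q}$ on a set of measure at least $3/4$.

\emph{Step 2: $\psi$ is small on whole balls.}
Let $\mathcal B$ be the ball of radius $r:=q/(16s\sqrt\nu)$ in the space of block-diagonal Hermitian matrices. This space has dimension $m\nu\le n^2$.
Call $U$ \emph{good} if the closed set $E:=\{X\in\mathcal B:|\psi(Ue^{iX})|\le n^{-6q}\}$ has at least half the volume of $\mathcal B$.
By Step 1 and Fubini's theorem, the good $U$ have measure at least $1/2$.

Fix a good $U$ and any $X_0\in\mathcal B$.
In polar coordinates about $X_0$, the volume element along a ray is proportional to $t^{m\nu-1}dt$.
So there is $X_1\in\mathcal B$ such that $\{t\in[0,1]:X_0+t(X_1-X_0)\in E\}$ has length at least $\delta:=1/(2m\nu)$.
Choose points $t_1<\dots<t_q$ in this set with gaps of at least $\delta/q$.

By (\ref{type}) and the Lie product formula, $u(t):=\psi(Ue^{i(X_0+t(X_1-X_0))})$ extends to an entire function with $|u(t)|\le e^{q|\mathrm{Im}\,t|/8}$.
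We interpolate $u$ at $t_1,\dots,t_q$.
The values at $0$ of the Lagrange basis polynomials have moduli adding up to at most
\[ \sum_{i=1}^q\frac{(q/\delta)^{q-1}}{(i-1)!(q-i)!}\le(2e/\delta)^q\le n^{3q}. \]
Hermite's integral formula on the circle $|t|=4$ bounds the interpolation error at $0$ by $e^{q/2}3^{-q}$.
Therefore
\[ |\psi(Ue^{iX_0})|=|u(0)|\le n^{-3q}+e^{q/2}3^{-q}\le e^{-q/2}. \]

\emph{Step 3.}
Apply (\ref{conc}) to the set of good $U$.
The quantity $mr^2$ is of order $\nu m/\log^{12}n$, so the exceptional set has measure at most $2e^{-c_1mr^2}\le e^{-S}$.
\end{proof}

\subsection{The communication bound}

\begin{theorem}\label{thm-comm}
A randomized protocol which solves the spectral problem with probability at least $0.9$ on every promised input uses more than $S/2$ bits in the worst case.
\end{theorem}

\begin{proof}
Suppose that a protocol always uses at most $S/2$ bits.
For $\phi\in\Real^B$, draw $(U_1,\dots,U_K)$ with density $Z^{-B}$ times the left-hand side of (\ref{expand}), with respect to Haar measure on $G^K$.
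The blocks $W_j$ are then independent with laws $\mu_{\phi_j}$.
Let $P(\phi)$ be the probability that the protocol answers ``even''.
By (\ref{expand}), we can write $P(\phi)=\sum_kc_ke^{-i\fv k\phi}$.

For fixed random numbers, the protocol partitions $G^K$ into at most $2^{S/2}$ product sets $A_1\times\dots\times A_K$.
On such a set,
\[ \int\tr\Pi_k(W)=\tr\Big(\int_{A_K}\Pi_k\cdots\int_{A_1}\Pi_k\Big). \]
If $k$ is high and all $|A_l|\ge e^{q-S}$, Lemma~\ref{lem-decay} bounds this by $(2e^{-q/2})^K\dim\Pi_k\prod_l|A_l|$.
The other product sets have total measure at most $2^{S/2}e^{q-S}$.
Since $Z\ge1$, and since both $Kq$ and $S$ are much larger than $s\nu$,
\[ \sum_{k\text{ high}}|c_k|\le4^{s\nu}\big((2e^{-q/2})^K+2^{S/2}e^{q-S}\big)\le e^{-\nu}. \]

Delete the high frequencies from $P$, and replace each remaining $k_j$ by its residue modulo $m$ of least absolute value.
The resulting trigonometric polynomial $\tilde P$ has total degree at most $\eta\nu$, and degree at most $(m-1)/2$ in each variable.
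On the lattice $(\frac{2\pi}m\Int)^B$, it differs from $P$ by at most $e^{-\nu}$.
Trigonometric interpolation at $m$ equally spaced points has Lebesgue constant at most $C_1\log m$, so
\[ \max_{\phi\in\Real^B}|\tilde P(\phi)|\le L:=2(C_1\log m)^B. \]
Applying the Phragm\'en--Lindel\"of principle to $t\mapsto\tilde P(\phi+ty)$ gives $|\tilde P(\phi+iy)|\le Le^{\eta\nu\norm y_\infty}$.
Cauchy's estimate on a polydisc of radius $1/(\eta m)$ then yields $|\partial_1\cdots\partial_B\tilde P|\le L(e\eta m)^B$ on $\Real^B$.
With $\varphi$ from Lemma~\ref{lem-spectrum}, we have $\eta m\varphi\log m=O(1/\log n)$. Hence
\[ \Big|\sum_{\sigma\in\{0,1\}^B}(-1)^{\sigma_1+\dots+\sigma_B}P(\varphi\sigma)\Big|\le L(e\eta m\varphi)^B+2^Be^{-\nu}<0.1. \]

On the other hand, let $\phi=\varphi\sigma$.
By Lemma~\ref{lem-spectrum}, with probability at least $1-n^{-9}$ the promise holds and the close blocks are exactly those with $\sigma_j=1$.
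So $P(\varphi\sigma)\ge0.8$ when $\sum_j\sigma_j$ is even, and $P(\varphi\sigma)\le0.2$ when it is odd.
The alternating sum is therefore at least $0.6$, which is a contradiction.
\end{proof}

\section{Lower complexity bound for the vector methods}\label{sec-lower}

We keep the notation of Section~\ref{sec-comm} and assume in addition that
\begin{equation}\label{fit}
4K\nu\le n,\qquad32K^{3/2}m\sqrt\nu\,\eps\le1.
\end{equation}

\subsection{The objective functions and their simulation}

Identify $4K\nu$ of the coordinates with vectors $u_1,\dots,u_K,y_1,\dots,y_K\in\Cx^\nu$. The remaining coordinates will not affect the objective function.
On $\Cx^\nu$, let $\norm\cdot_\infty$ denote the largest absolute value of a real or imaginary part of an entry.
For a unit vector $z\in\Cx^\nu$, put $\kappa:=a/\sqrt{2K}$, $y_0:=(y_K+\kappa z)/(1+a)$, and
\begin{equation}\label{hard}
f_z:=\frac1{4K}\sum_{l=1}^K\big(\norm{u_l-y_{l-1}}_\infty+\norm{y_l-U_lu_l}_\infty\big).
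\end{equation}
Let $A:=(1+a)I-W$, and note that $\norm{A^{-1}}\le1/a$.

\begin{lemma}\label{lem-instance}
The function $f_z$ belongs to $\mathcal F_n$, and every $\eps$-solution satisfies $\norm{A(y_0/\kappa)-z}\le1/4$.
\end{lemma}

\begin{proof}
Each of the $2K$ norms in (\ref{hard}) is convex and $\sqrt2$-Lipschitz, so $f_z$ is convex and $1$-Lipschitz.
It vanishes at the point given by $u_1=\kappa A^{-1}z$, $y_l=U_lu_l$, and $u_{l+1}=y_l$.
This point has norm at most $\sqrt{2K}\kappa/a=1$.
If $f_z\le\eps$, the triangle inequality gives
\[ \norm{Ay_0-\kappa z}=\norm{y_K-Wy_0}\le4K\sqrt{2\nu}\,\eps. \]
The right-hand side is at most $\kappa/4$, by (\ref{fit}) and $a\ge1/m$.
\end{proof}

The purpose of the duplicated variables $u_l$ and $y_{l-1}$ is the following.

\begin{proposition}\label{prop-simulate}
Suppose that all players know $z$.
Then they can simulate a vector method of cost $T$ on $f_z$, with a valid oracle, by broadcasting $O(KbT)$ bits.
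At the end, all of them know the component $y_K$ of the output.
\end{proposition}

\begin{proof}
Player $l$ maintains the registers of the coordinates of $u_l$.
Every player maintains the controller, using the shared random numbers, and the registers of all coordinates outside $u_1,\dots,u_K$.
Local operations need no communication.
For a reduction, each player broadcasts the sum over the coordinates of $u_l$.

Consider an oracle call.
Player $l$ knows $U_l$, $u_l$, $y_{l-1}$, and $y_l$, and can thus evaluate both norms in the $l$-th summand of (\ref{hard}).
The player broadcasts the value of this summand, with an error of at most $2^{-b}/K$.
For each of the two norms, the player also broadcasts the first real coordinate attaining the maximum, and its sign.

These indices and signs define a subgradient of $f_z$.
Its components in $y_1,\dots,y_K$ are known multiples of the announced coordinate vectors, so every player can compute them.
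Its component in $u_l$ involves only a coordinate vector and one row of $U_l$, so player $l$ can compute it.
Thus all registers can be updated.
Each operation takes $O(K(b+\log n))=O(Kb)$ bits.
\end{proof}

\subsection{Proof of the lower bound}

\begin{theorem}\label{lower}
Under (\ref{fit}), every vector method which solves $\mathcal F_n$ to accuracy $\eps$ has cost $T\ge\nu m/(b\log^{24}n)$.
\end{theorem}

\begin{proof}
We use the method to solve the spectral problem.

\emph{Solving a linear system.}
Given a commonly known unit vector $z$, Lemma~\ref{lem-instance} and Proposition~\ref{prop-simulate} produce a commonly known vector $\xi$.
With probability at least $2/3$, it satisfies $\norm{A\xi-z}\le1/4$, and hence $\norm\xi\le2/a$.
If $\norm\xi\le2/a$, the players apply $U_1,\dots,U_K$ to $\xi$ in turn, each broadcasting the result with $O(\log n)$ bits per entry.
They then all know $A\xi-z$ up to $n^{-100}$ and can test the residual.

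After at most $O(\log n)$ attempts, they have a residual of at most $1/2$, except with probability $1/n$.
They repeat this on the normalized residual $O(\log n)$ times.
In this way they compute $aA^{-1}z$, for any commonly known $z$, up to an error of $n^{-50}\norm z$.

\emph{Separating the two kinds of blocks.}
The matrix $aA^{-1}$ is a normal, block-diagonal contraction.
An eigenvalue $e^{it}$ of $W$ gives an eigenvalue of $aA^{-1}$ of modulus
\[ a\big(a^2+4(1+a)\sin^2(t/2)\big)^{-1/2}. \]
This is at least $1/2$ for $|t|\le a$, and at most $1/6$ for $10a\le|t|\le\pi$.

The players draw a common standard Gaussian vector $\gamma\in\Cx^\nu$ and compute $(aA^{-1})^j\gamma$ for $j:=\lceil8\log n\rceil$, up to an error of $n^{-40}$.
With probability $1-O(1/n)$, we have $\norm\gamma\le n$, and in every close block $\gamma$ has a component of modulus at least $1/n$ along an eigenvector with $|t|\le a$.
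The part of $(aA^{-1})^j\gamma$ in a close block then has norm at least $2^{-j}/n$.
Its part in a far block has norm at most $6^{-j}n$.
Thus the players classify all blocks correctly with probability at least $0.9$.

\emph{Counting the bits.}
The protocol makes $O(\log^3n)$ attempts, each of which takes $O(KbT+K\nu\log n)$ bits.
The total is $O(bT\log^{10}n+\nu\log^{11}n)$, and it exceeds $S/2$ by Theorem~\ref{thm-comm}.
Since $m\ge\log^{30}n$, the second term is negligible compared with $S$, and the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} (b)]
Let $n_0:=\min\{n,\eps^{-2}\}$. Then $N(n,\eps)=\min\{n_0^2,\sqrt{n_0}/\eps\}$. Put
\[ \nu_0:=\frac{n_0}{\log^{90}n},\qquad m_0:=\min\Big\{\nu_0,\ \frac1{\eps\sqrt{\nu_0}\log^{11}n}\Big\}. \]
If $\nu_0<\log^{31}n$, then $N(n,\eps)$ is at most a power of $\log n$, and the claim is trivial for $C$ large.
Otherwise $m_0\ge\log^{31}n$.
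Choose an odd $m\in[m_0/2,m_0]$ and put $B:=\lfloor\nu_0/m\rfloor$.
Then (\ref{fit}) holds, and $\nu m\ge\nu_0m_0/4\ge N(n,\eps)/\log^{181}n$.
Theorem~\ref{lower} completes the proof.
\end{proof}

\subsection{Particular cases}

Here $\tilde O$ and $\tilde\Omega$ hide powers of $\log(n/\eps)$, and we assume $b=\tilde O(1)$.

\begin{corollary}\label{cor-cheap}
Consider a vector method which solves $\mathcal F_n$ to accuracy $\eps$.
\begin{itemize}
\item[(a)] If it uses $\tilde O(1)$ reductions per oracle call, it makes $\tilde\Omega(N(n,\eps))$ oracle calls.
\item[(b)] If it makes $\tilde O(n)$ oracle calls and $\eps\le n^{-3/2}$, it uses $\tilde\Omega(n^2)$ reductions.
\end{itemize}
\end{corollary}

\begin{proof}
Part (a) is immediate from Theorem~\ref{main} (b).
For (b), that theorem bounds the total cost from below by $n^2/(b\log^Cn)$. If the oracle calls account for half of this, then $n=\tilde O(1)$ and the claim is trivial.
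\end{proof}

Part (a) applies to the methods of Example~\ref{ex} (i), however their weights, scaling parameters, and auxiliary functions are chosen.
It also applies to diagonal preconditioning, and to bundle and quasi-Newton methods with $\tilde O(1)$ inner products per iteration.
Method~\ref{alg} is optimal among all of these for $n^{-3/2}\le\eps\le n^{-1/2}$, up to logarithmic factors.

\begin{remark}
Proposition~\ref{prop-simulate} remains valid if a local operation may act jointly on all coordinates of one of the $2K$ vectors $u_l$, $y_l$.
The lower bound therefore also covers dense preconditioners and arbitrary prox-functions which are block separable for this partition into polylogarithmically many blocks.
\end{remark}

\section{Concluding remarks}

We have determined, up to logarithmic factors, the cost of non-smooth convex minimization by vector methods for all dimensions and accuracies.
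Between the subgradient regime and the cutting-plane regime there is exactly one further regime, with complexity $\sqrt n/\eps$.

The following questions are not settled by our results.
\begin{itemize}
\item Our lower bound restricts the interaction between coordinates, not the memory or the number of arithmetic operations. We do not know whether $\sqrt n/\eps$ is also optimal for all methods with nearly linear memory in the model of \cite{WS19}.
\item The lower bound needs finite-precision reductions, and it does not cover an arbitrary non-separable prox-function. Its logarithmic factors are large and have not been optimized.
\item For smooth functions, one gradient can carry a full matrix-vector product between blocks, so Proposition~\ref{prop-simulate} does not apply. The analogue of (\ref{N}) for the structured problems of \cite{IF16} remains open.
\end{itemize}

\end{document}
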